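\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{question}{Question}
\newtheorem*{problem_g}{The density gap problem}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercustomcor{#1}\innercustomcor}{\endinnercustomcor}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
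\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[On the density gap in all dimensions]{On the density gap for minimal submanifolds and self-shrinkers in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the density gap in the regularity theorems of Allard and Brakke has a positive lower bound that depends neither on the dimension nor on the codimension. More precisely, for a nonzero stationary integral $n$-varifold $V$ in $\R^{n+k}$, we show the equivalence of the following conditions:
\begin{itemize}
\item[(1)] $V$ is an affine $n$-plane with multiplicity one;
\item[(2)] the density of $V$ at infinity is at most $15/14$.
\end{itemize}
We deduce this from a result on self-shrinkers: a possibly singular self-shrinker whose Gaussian area is at most $15/14$ is a plane.

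As consequences, a closed minimal submanifold of a unit sphere that is not a great sphere has more than $15/14$ times the volume of a great sphere of the same dimension, every singular point of a stationary integral varifold has density greater than $15/14$, and every closed submanifold of a Euclidean space has entropy greater than $15/14$. No constant greater than $\sqrt2$ has these properties. We also obtain a dimension-free Poincar\'e inequality on self-shrinkers of Gaussian area less than $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the monotonicity formula, the density at infinity of a properly immersed minimal submanifold of a Euclidean space is at least $1$, and the value $1$ is attained only by planes. This paper is about the next possible value.

\begin{problem_g}
How close to $1$ can the density at infinity of a non-flat minimal variety be? In particular, how close can the volume of a minimal submanifold of a sphere be to the volume of a great sphere?
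\end{problem_g}

In each fixed dimension there is a gap. This is the content of two classical results, the first of which is a consequence of Allard's regularity theorem.

\begin{theorem}[Allard \cite{Allard}]\label{thm:allard}
There is $\varepsilon(n,k)>0$ such that every nonzero stationary integral $n$-varifold in $\R^{n+k}$ with density at infinity less than $1+\varepsilon(n,k)$ is a plane.
\end{theorem}

\begin{theorem}[Cheng, Li and Yau \cite{CLY}]\label{thm:cly}
There is an explicit $\varepsilon(m)>0$ such that every closed $m$-dimensional minimal submanifold $M$ of a unit sphere that is not totally geodesic satisfies $\Vol(M)>(1+\varepsilon(m))\Vol(\Sp^m)$.
\end{theorem}

The constant of Cheng, Li and Yau tends to zero rapidly as $m\to\infty$; see \cite{GeLi} for improvements under additional hypotheses. For hypersurfaces, the conjecture of Solomon and Yau identifies the optimal constant with that of a Clifford hypersurface, as Marques and Neves \cite{MN} proved for surfaces in $\Sp^3$. The densities of the corresponding cones do not tend to $1$, but to $\sqrt2$. Ilmanen and White \cite{IW} asked for the infimum, over all dimensions, of the density of an area-minimizing hypersurface at a singular point. They proved that it is $\sqrt2$ if one only admits topologically nontrivial cones with an isolated singularity (see also \cite{BW2}). For recent classifications of two-dimensional minimizers of small density, see \cite{CL} and \cite{EFM}.

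The dimension-free bounds known to us concern hypersurfaces, or need an additional hypothesis such as the presence of a double point. This leaves the following question.

\begin{question}\label{q:minimal}
Do Theorems \ref{thm:allard} and \ref{thm:cly} hold with one constant $\varepsilon>0$ for all dimensions and codimensions?
\end{question}

We show that they do.

\begin{customthm}{\ref{thm:bernstein}}
Let $V$ be a nonzero stationary integral $n$-varifold in $\R^{n+k}$. Then the following conditions are equivalent:
\begin{itemize}
\item[(1)] $V$ is an affine $n$-plane with multiplicity one;
\item[(2)] $\theta^n(V):=\lim\limits_{r\to+\infty}\dfrac{V(B_r(0))}{\omega_nr^n}\le\dfrac{15}{14}$.
\end{itemize}
\end{customthm}

\begin{customcor}{\ref{cor:sphere}}
Let $M$ be a closed $m$-dimensional manifold, $m\ge1$, minimally immersed in a unit sphere of any dimension. If $\Vol(M)\le\frac{15}{14}\Vol(\Sp^m)$, then the immersion is an embedding onto a great sphere.
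\end{customcor}

The problem has a parabolic counterpart. By the regularity theorems of Brakke \cite{Brakke} and White \cite{White}, the Gaussian area of a non-flat self-shrinker is at least $1+\varepsilon(n,k)$. For closed hypersurfaces, the sharp bound is given by the round sphere (see \cite{CIMW}, \cite{BW1} and \cite{Zhu}). In higher codimension, Colding and Minicozzi \cite{CM} bounded the dimension of the linear span of a self-shrinker by $C_n$ times its entropy.

\begin{question}\label{q:shrinker}
Is the Gaussian area of non-flat self-shrinkers bounded away from $1$, uniformly in the dimension and the codimension?
\end{question}

Since minimal cones are self-shrinkers, Question \ref{q:shrinker} contains Question \ref{q:minimal}. Our main result answers it, with no assumption of smoothness, compactness or orientability (see Definition \ref{def:shrinker}).

\begin{customthm}{\ref{thm:main}}
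Let $V$ be an $n$-dimensional shrinker in $\R^{n+k}$ with Gaussian area $\lambda\le 15/14$. Then $V$ is an $n$-dimensional linear subspace with constant multiplicity $\lambda$. In particular, $\lambda=1$ if $V$ is integral.
\end{customthm}

We do not determine the best universal constant. By Examples \ref{ex:spheres} and \ref{ex:simons}, it lies between $15/14$ and $\sqrt2$.

Theorem \ref{thm:bernstein} is a gap version of the density criterion in the parametric Bernstein theorem of Sampaio and da Silva \cite[Theorem 4.1]{SS}. They compute the density at infinity, which is the same for all centers, on the tangent cone at infinity. When it equals $1$, the monotone area ratio at a point is trapped between two equal values, and rigidity follows. We also trap the ratio, but in Gaussian form and at all centers at once. The ratios then become the row sums of a \emph{symmetric} kernel $K_t(x,y)$, and these sums lie between $1$ and $\lambda$. The symmetry lets us integrate by parts in the center as well, and the error produced is absorbed by the square term of the monotonicity formula. The outcome is the following inequality, in which the dimension does not appear.

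\begin{customthm}{\ref{thm:twopoint}}[Two-point inequality]
Let $V$ be a shrinker with Gaussian measure $\mu$ and Gaussian area $\lambda$. Then, for every $f\in\A$,
$$
(2-\lambda)\int f^2\,d\mu+\int_0^\infty e^{-t}(1-e^{-t})\,\E_t(\nabla f)\,dt\le\lambda\int|\nabla f|^2\,d\mu+\Big(\int f\,d\mu\Big)^2 .
$$
\end{customthm}

Here $\A$ is the space of smooth functions on $\R^{n+k}$ whose derivatives of all orders $j\ge0$ have polynomial growth, $\nabla$ is the tangential gradient, and
$$
\E_t(v)=\frac12\iint|v(x)-v(y)|^2K_t(x,y)\,d\mu(x)\,d\mu(y).
$$

Section \ref{sec:twopoint} contains the proof of this inequality and a first application to the spectrum of minimal submanifolds of spheres. In Section \ref{sec:gap} we use it to show that the codimension of a shrinker in its linear span is less than $1$ when $\lambda\le15/14$. Section \ref{sec:bernstein} treats minimal varieties.

Several ingredients come from elsewhere. Proposition \ref{prop:monotonicity} is Huisken's monotonicity formula \cite{Huisken}, written with the Mehler kernel. Proposition \ref{prop:comparison} is a version for shrinkers of the heat kernel comparison of \cite{CLY}, where the gap is also obtained by counting coordinate functions; the same counting is central in \cite{CM}. When $V$ is a plane, the proof of Theorem \ref{thm:twopoint} reduces to the semigroup proof of the Gaussian Poincar\'e inequality (see \cite{BGL}). Finally, the shrinker equation says that the tangent projection is a Stein kernel of $\mu$ in the sense of \cite{LNP}, and we use it in this form.

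\section{Preliminaries}

Throughout the paper $n,k\ge1$, $B_r(x)$ is the open ball in $\R^{n+k}$, and $\omega_n$ is the volume of the unit ball of $\R^n$. We write $D$ for the Euclidean gradient. Matrices carry the Hilbert--Schmidt norm.

\subsection{Varifolds and density at infinity}
We identify a rectifiable varifold with its weight measure, and refer to \cite{Simon} for the facts in this subsection.

\begin{definition}\label{def:varifold}
By an {\bf $n$-varifold} we mean a Radon measure $V=\vartheta\,\HH^n|_M$, where $M$ is countably $n$-rectifiable and $\vartheta\ge1$ almost everywhere on $M$. It is {\bf integral} if $\vartheta$ takes integer values.
\end{definition}

For $V$-almost every $y$ there is an $n$-dimensional subspace $T_y$ such that the measures $V_{y,r}(A)=r^{-n}V(y+rA)$ converge weakly to $\vartheta(y)\HH^n|_{T_y}$ as $r\to0$. We denote by $\Pi_y$ the orthogonal projection onto $T_y$, and we put
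$$
\Pi^\perp=I-\Pi,\qquad \nabla f=\Pi\,Df,\qquad \dv_VX=\tr(\Pi\,DX).
$$

\begin{definition}
$V$ is {\bf stationary} if $\int\dv_VX\,dV=0$ for every compactly supported $C^1$ vector field $X$.
\end{definition}

Let $V$ be stationary in $\R^{n+k}$. The monotonicity formula states that the ratio $\theta^n(V,x_0,r)=V(B_r(x_0))/(\omega_nr^n)$ is nondecreasing in $r$, and that if it is constant, then $\Pi_x^\perp(x-x_0)=0$ for almost every $x$. Its limit as $r\to0$ is the {\bf density} $\theta^n(V,x_0)$, which is at least $1$ on the support of $V$. Its limit as $r\to+\infty$ does not depend on $x_0$, and is the {\bf density at infinity} $\theta^n(V)$.

\subsection{Shrinkers}

\begin{definition}\label{def:shrinker}
The {\bf Gaussian measure} and the {\bf Gaussian area} of an $n$-varifold $V$ in $\R^{n+k}$ are
$$
\mu=(2\pi)^{-n/2}e^{-|x|^2/2}\,V,\qquad\lambda=\mu(\R^{n+k}).
$$
We call $V$ a {\bf shrinker} if $0<\lambda<\infty$ and
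\begin{equation}\label{eq:shrinker}
\int\dv_VX\,d\mu=\int x\cdot X\,d\mu
\end{equation}
for every compactly supported $C^1$ vector field $X$.
\end{definition}

Equation \eqref{eq:shrinker} is the weak form of $\vec H=-x^\perp$. A dilation by $\sqrt2$ gives the other usual normalization, $\vec H=-x^\perp/2$ with the weight $(4\pi)^{-n/2}e^{-|x|^2/4}$, and the same value of $\lambda$.

\begin{remark}\label{rem:cones}
{\rm Let $V$ be stationary, with $\theta^n(V,0,r)$ equal to a constant $\theta>0$. Then $\Pi_xx=x$ almost everywhere, so stationarity applied to $e^{-|x|^2/2}X$ gives \eqref{eq:shrinker}. Integrating in $r$, we see that $V$ is a shrinker with $\lambda=\theta$.}
\end{remark}

In the rest of this section $V$ is a shrinker. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\mu)$, and $\bar g=\lambda^{-1}\int g\,d\mu$. The same notation is used for vector-valued functions.

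\begin{lemma}\label{lem:moments}
For $0\le a<1/2$ we have $\int e^{a|x|^2}d\mu\le\lambda(1-2a)^{-n/2}$. Moreover, \eqref{eq:shrinker} holds for every vector field with components in $\A$.
\end{lemma}

\begin{proof}
Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, nonincreasing, compactly supported and equal to $1$ near $0$. For an integer $j\ge0$, the field $X=|x|^{2j}\chi(|x|/R)\,x$ satisfies $\dv_VX\le(n+2j)|x|^{2j}\chi(|x|/R)$. Inserting it in \eqref{eq:shrinker} and letting $R\to\infty$, we get
$$
\int|x|^{2j+2}d\mu\le(n+2j)\int|x|^{2j}d\mu .
$$
Thus the even moments of $|x|$ are at most $\lambda$ times those for the standard Gaussian measure of $\R^n$. Summing the exponential series gives the first assertion. The second follows by cutting off the field with $\chi(|x|/R)$.
\end{proof}

\subsection{The drift Laplacian}
For $f\in\A$, put $Lf=\tr(\Pi\,D^2f)-x\cdot Df$. Taking $X=g\,Df$ in \eqref{eq:shrinker}, we obtain
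\begin{equation}\label{eq:parts}
\langle Lf,g\rangle=-\langle\nabla f,\nabla g\rangle=\langle f,Lg\rangle,\qquad f,g\in\A .
\end{equation}
Hence $L$ is a well-defined, symmetric and nonpositive operator on the dense subspace of $L^2(\mu)$ given by $\A$. We denote by $P_t$ the semigroup generated by its Friedrichs extension. By construction, $\A$ is dense in the domain of the associated quadratic form, and $P_t1=1$ because $L1=0$.

By the chain rule, the form $\|\nabla f\|^2$ on $\A$ is Markovian. The closure of a closable Markovian symmetric form is a Dirichlet form, and so its semigroup preserves positivity (see \cite[Theorems 3.1.1 and 1.4.1]{FOT}). Thus $P_tg\ge0$ whenever $g\ge0$.

\subsection{The Mehler kernel}
For $t>0$ we always write
$$
\rho=e^{-t},\qquad\sigma=1-\rho^2 .
$$

\begin{definition}
The {\bf $n$-dimensional Mehler kernel} on $\R^{n+k}$ is
$$
K=K_t(x,y)=\sigma^{-n/2}\exp\Big(\frac{2\rho\,x\cdot y-\rho^2(|x|^2+|y|^2)}{2\sigma}\Big).
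$$
\end{definition}

The kernel is symmetric, it is a Schwartz function of each variable, and it tends to $1$ as $t\to\infty$. Since $2x\cdot y\le|x|^2+|y|^2$, we have
\begin{equation}\label{eq:bound}
0<K_t(x,y)\le\sigma^{-n/2}e^{(|x|^2+|y|^2)/4}.
\end{equation}
All double integrals below are taken with respect to $d\mu(x)\,d\mu(y)$. By \eqref{eq:bound} and Lemma \ref{lem:moments}, when $K_t$ is integrated against a function of polynomial growth, we may use Fubini's theorem, differentiate in $t$, and let $t\to\infty$ under the integral sign.

We put
$$
\xi=D_x\log K=\frac{\rho}{\sigma}(y-\rho x),\qquad\eta=D_y\log K=\frac{\rho}{\sigma}(x-\rho y),
$$
$$
p=\Pi_x^\perp\xi,\qquad q=\Pi_y^\perp\eta .
$$
Exchanging $x$ and $y$ exchanges $p$ and $q$. Note also that
\begin{equation}\label{eq:xieta}
\xi=\rho\,(y-\eta).
\end{equation}

\begin{lemma}\label{lem:heat}
$\partial_tK-L_xK=|p|^2K$.
\end{lemma}

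\begin{proof}
Since $\partial_t\rho=-\rho$ and $\partial_t\sigma=2\rho^2$,
$$
\partial_t\log K=-\frac{n\rho^2}{\sigma}+\frac{\rho^2(|x|^2+|y|^2)-\rho(1+\rho^2)\,x\cdot y}{\sigma^2}=-\frac{n\rho^2}{\sigma}+|\xi|^2-x\cdot\xi .
$$
Also $D^2_xK=(\xi\otimes\xi-\rho^2\sigma^{-1}I)K$ and $\tr\Pi_x=n$, so that
$$
L_xK=\Big(-\frac{n\rho^2}{\sigma}+|\Pi_x\xi|^2-x\cdot\xi\Big)K .
$$
The lemma follows by subtraction.
\end{proof}

\subsection{Monotonicity at all centers}
We write $(K_tg)(y)=\int K_t(x,y)g(x)\,d\mu(x)$ and $G_t=K_t1$.

\begin{proposition}\label{prop:monotonicity}
For $\mu$-almost every $y$ the following hold:
\begin{itemize}
\item[(i)] $\liminf_{t\to0}(K_tg)(y)\ge g(y)$ for every continuous function $g\ge0$;
\item[(ii)] $\partial_tG_t(y)=\int|p|^2K\,d\mu(x)$ and $1\le G_t(y)\le\lambda$ for all $t>0$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $K_t(x,y)\,d\mu(x)=(2\pi\sigma)^{-n/2}e^{-|x-\rho y|^2/(2\sigma)}dV(x)$. With $r=\sqrt\sigma$, this gives
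$$
(K_tg)(y)=(2\pi)^{-n/2}\int\exp\Big(-\frac12\Big|z+\frac{1-\rho}{r}\,y\Big|^2\Big)g(y+rz)\,dV_{y,r}(z).
$$
As $t\to0$ we have $r\to0$ and $(1-\rho)/r\to0$. The integrand is nonnegative and converges locally uniformly to $e^{-|z|^2/2}g(y)$. At each point $y$ where $T_y$ exists and $\vartheta(y)\ge1$, the lower limit is therefore at least $\vartheta(y)g(y)\ge g(y)$. This proves (i).

The formula in (ii) follows from Lemma \ref{lem:heat}, since $\int L_xK\,d\mu(x)=0$ by \eqref{eq:parts}. So $G_t(y)$ is nondecreasing in $t$. Its limit at $0$ is at least $1$ by (i), and its limit at $\infty$ is $\lambda$.
\end{proof}

By (ii), the symmetry of the kernel and Schur's test, $K_t$ is a bounded self-adjoint operator on $L^2(\mu)$. For a scalar or vector-valued $g\in L^2(\mu)$ we have
\begin{equation}\label{eq:energy}
\E_t(g)=\frac12\iint|g(x)-g(y)|^2K=\int G_t|g|^2d\mu-\langle g,K_tg\rangle .
\end{equation}

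\subsection{Comparison with the heat semigroup}

\begin{proposition}\label{prop:comparison}
For every bounded measurable function $g$ and every $t>0$,
$$
\E_t(g)\ge\|g\|^2-\langle g,P_tg\rangle .
$$
\end{proposition}

\begin{proof}
We first show that the bounded self-adjoint operator $R=K_t-P_t$ preserves positivity. By density, it suffices to consider a smooth compactly supported $f\ge0$. The functions $w_s=K_sf$ belong to $\A$, and $s\mapsto w_s$ is a $C^1$ map from $(0,\infty)$ to $L^2(\mu)$. Lemma \ref{lem:heat} gives $\partial_sw_s-Lw_s\ge0$. Hence, for $0<s<t$,
$$
\frac{d}{ds}P_{t-s}w_s=P_{t-s}(\partial_sw_s-Lw_s)\ge0,
$$
and so $w_t\ge P_{t-s}w_s\ge P_{t-s}\min(w_s,f)$. By Proposition \ref{prop:monotonicity}(i) and dominated convergence, $\min(w_s,f)\to f$ in $L^2(\mu)$ as $s\to0$. Therefore $K_tf\ge P_tf$.

Now let $g=\sum_ig_i1_{A_i}$, where $\{A_i\}$ is a finite measurable partition of $\R^{n+k}$. Then
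$$
\langle R1,g^2\rangle-\langle g,Rg\rangle=\frac12\sum_{i,j}(g_i-g_j)^2\langle1_{A_i},R1_{A_j}\rangle\ge0 .
$$
By uniform approximation, the left-hand side is nonnegative for every bounded $g$. In view of \eqref{eq:energy} and $P_t1=1$, this is the assertion.
\end{proof}

\section{The two-point inequality}\label{sec:twopoint}

In this section we apply the monotonicity formula to a function that depends on the center as well as on the variable of integration.

\begin{theorem}[Two-point inequality]\label{thm:twopoint}
Let $V$ be a shrinker with Gaussian measure $\mu$ and Gaussian area $\lambda$. Then, for every $f\in\A$,
\begin{equation}\label{eq:twopoint}
(2-\lambda)\|f\|^2+\int_0^\infty\rho(1-\rho)\,\E_t(\nabla f)\,dt\le\lambda\|\nabla f\|^2+\Big(\int f\,d\mu\Big)^2 .
\end{equation}
\end{theorem}

\subsection{Proof of the two-point inequality}

\begin{proof}[Proof of Theorem \ref{thm:twopoint}]
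Put $v=\nabla f$, $S=S(x,y)=f(x)+f(y)$ and
$$
\Phi(t)=\frac12\iint S^2K .
$$

\begin{claim}\label{claim:derivative}
$\displaystyle\Phi'(t)=\iint\Big(\frac12S^2|q|^2+\rho\,S\,v(x)\cdot q-\rho\,v(x)\cdot v(y)\Big)K$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:derivative}]
By Lemma \ref{lem:heat} and by \eqref{eq:parts} in the variable $x$,
\begin{equation}\label{eq:first}
\Phi'(t)=\frac12\iint S^2|p|^2K-\iint S\,v(x)\cdot\xi\,K .
\end{equation}
Since $S$ and $K$ are symmetric, we may replace $|p|^2$ by $|q|^2$ in the first integral.

To treat the second one, fix $x$ and a vector $a\in\R^{n+k}$. Equation \eqref{eq:shrinker} in the variable $y$, for the field $X(y)=S(x,y)K(x,y)\,a$, reads
$$
\int S\,(a\cdot y)\,K\,d\mu(y)=\int\big(a\cdot v(y)+S\,a\cdot\Pi_y\eta\big)K\,d\mu(y).
$$
By \eqref{eq:xieta} and $\eta-\Pi_y\eta=q$, it follows that
$$
\int S\,(a\cdot\xi)\,K\,d\mu(y)=\rho\int\big(a\cdot v(y)-S\,a\cdot q\big)K\,d\mu(y).
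$$
We take $a=v(x)$, integrate in $x$, and substitute in \eqref{eq:first}.
\end{proof}

\begin{claim}\label{claim:lower}
$\Phi'(t)\ge\rho(1-\rho)\,\E_t(v)-\rho\lambda\|v\|^2$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:lower}]
The vector $q$ is orthogonal to $T_y$, and $v(y)\in T_y$. Hence $v(x)\cdot q=(v(x)-v(y))\cdot q$, and completing the square gives
$$
\frac12S^2|q|^2+\rho\,S\,v(x)\cdot q\ge-\frac{\rho^2}{2}|v(x)-v(y)|^2 .
$$
By \eqref{eq:energy} and Proposition \ref{prop:monotonicity}(ii),
$$
\iint v(x)\cdot v(y)\,K=\int G_t|v|^2d\mu-\E_t(v)\le\lambda\|v\|^2-\E_t(v).
$$
So Claim \ref{claim:derivative} yields $\Phi'(t)\ge-\rho^2\E_t(v)+\rho\,\E_t(v)-\rho\lambda\|v\|^2$.
\end{proof}

It remains to examine the two ends of the time interval. Since $K_t\to1$ as $t\to\infty$,
$$
\lim_{t\to\infty}\Phi(t)=\lambda\|f\|^2+\Big(\int f\,d\mu\Big)^2 .
$$
Proposition \ref{prop:monotonicity}(i), applied to $g=S(\cdot,y)^2$, and Fatou's lemma give
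$$
\liminf_{t\to0}\Phi(t)\ge2\|f\|^2 .
$$
We integrate Claim \ref{claim:lower} over $[t_1,t_2]$ and let $t_1\to0$ and $t_2\to\infty$. As $\int_0^\infty\rho\,dt=1$, the result is \eqref{eq:twopoint}.
\end{proof}

\subsection{Some examples}

\begin{example}
{\rm Let $V$ be an $n$-dimensional linear subspace with multiplicity one. Then $\lambda=1$, and \eqref{eq:twopoint} is an equality for every affine function $f$.}
\end{example}

The next example shows that the factor $2-\lambda$ vanishes at the right value.

\begin{example}
{\rm Let $n\ge3$ and let $V$ be the union of $\R^n\times\{0\}$ and $\{0\}\times\R^n$. It is a shrinker with $\lambda=2$. Let $\chi$ be a smooth function that vanishes near $0$ and equals $1$ on $[1,\infty)$. For $x=(x',x'')$ put $f_\delta(x)=\chi(|x|/\delta)(|x'|^2-|x''|^2)/|x|^2$. Then $\int f_\delta\,d\mu=0$, and as $\delta\to0$ we have $\|f_\delta\|^2\to2$ and $\|\nabla f_\delta\|^2=O(\delta^{n-2})$. Thus no Poincar\'e inequality holds on $V$.}
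\end{example}

\subsection{First consequences}

\subsubsection{A dimension-free Poincar\'e inequality}
Recall that $\lambda\ge1$ by Proposition \ref{prop:monotonicity}.

\begin{corollary}\label{cor:poincare}
Let $V$ be a shrinker with $\lambda<2$, and put $\gamma=(2-\lambda)/\lambda\in(0,1]$. Then:
\begin{itemize}
\item[(i)] $\|\nabla f\|^2\ge\gamma\|f-\bar f\|^2$ for every $f\in\A$;
\item[(ii)] $\E_t(g)\ge\gamma(1-\rho)\|g-\bar g\|^2$ for every $t>0$ and every bounded measurable $g$, scalar or vector-valued.
\end{itemize}
\end{corollary}

\begin{proof}
Item (i) follows from \eqref{eq:twopoint} applied to $f-\bar f$. For (ii), we may assume that $g$ is scalar and $\bar g=0$. Inequality (i) extends to the domain of the closed form, so the spectral theorem gives $\langle g,P_tg\rangle\le\rho^\gamma\|g\|^2$. By concavity, $1-\rho^\gamma\ge\gamma(1-\rho)$. Now apply Proposition \ref{prop:comparison}.
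\end{proof}

\subsubsection{The first eigenvalue of a minimal submanifold of a sphere}

\begin{corollary}
Let $M$ be a closed $m$-dimensional minimal submanifold of a unit sphere, $m\ge1$, with $\theta=\Vol(M)/\Vol(\Sp^m)<2$. Then every positive eigenvalue of the Laplacian of $M$ is at least $\gamma(\gamma+m-1)$, where $\gamma=(2-\theta)/\theta$.
\end{corollary}

\begin{proof}
The cone over $M$ is stationary and, by Remark \ref{rem:cones}, it is a shrinker with $\lambda=\theta$. Its density is everywhere less than $2$, so $M$ is embedded. Let $\varphi$ be an eigenfunction with eigenvalue $\alpha(\alpha+m-1)$, $\alpha>0$. Extend it smoothly to the sphere and put $f(x)=|x|^\alpha\varphi(x/|x|)$. Then $\bar f=0$, and Corollary \ref{cor:poincare}(i) holds for $f$, as one sees by cutting off $f$ near the origin. In polar coordinates,
$$
\frac{\|\nabla f\|^2}{\|f\|^2}=\alpha(2\alpha+m-1)\,\frac{\int_0^\infty r^{2\alpha+m-2}e^{-r^2/2}dr}{\int_0^\infty r^{2\alpha+m}e^{-r^2/2}dr}=\alpha .
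$$
Hence $\alpha\ge\gamma$.
\end{proof}

\section{The gap theorem for shrinkers}\label{sec:gap}

\begin{theorem}\label{thm:main}
Let $V$ be an $n$-dimensional shrinker in $\R^{n+k}$ with Gaussian area $\lambda\le 15/14$. Then $V$ is an $n$-dimensional linear subspace with constant multiplicity $\lambda$. In particular, $\lambda=1$ if $V$ is integral.
\end{theorem}

\begin{proof}
Put $\gamma=(2-\lambda)/\lambda$. Since $1\le\lambda\le15/14$, we have
\begin{equation}\label{eq:kappa}
\kappa:=\frac{\lambda-1}{\gamma}=\frac{\lambda(\lambda-1)}{2-\lambda}\le\frac{15}{182}<\frac1{12}.
\end{equation}

Equation \eqref{eq:shrinker}, for constant and for linear vector fields, gives
$$
\int x\,d\mu=0,\qquad\int x\otimes x\,d\mu=\int\Pi\,d\mu=\lambda\,\overline\Pi .
$$
The matrix $\overline\Pi$ is symmetric, $0\le\overline\Pi\le I$ and $\tr\overline\Pi=n$. Let $e_1,\dots,e_{n+k}$ be an orthonormal basis of eigenvectors of $\overline\Pi$, with eigenvalues $c_i\in[0,1]$. Put $f_i(x)=x\cdot e_i$ and $v_i=\nabla f_i=\Pi e_i$. Then $|v_i|^2=e_i\cdot\Pi e_i$ and $\bar v_i=c_ie_i$, so that
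$$
\bar f_i=0,\qquad\|f_i\|^2=\|v_i\|^2=\lambda c_i,\qquad\|v_i-\bar v_i\|^2=\lambda c_i(1-c_i).
$$
By Corollary \ref{cor:poincare}(ii),
\begin{equation}\label{eq:mixing}
\E_t(v_i)\ge\gamma\lambda(1-\rho)\,c_i(1-c_i).
\end{equation}

We first show that no eigenvalue is small unless it is zero.

\begin{claim}\label{claim:each}
If $c_i>0$, then $1-c_i\le6\kappa$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:each}]
Theorem \ref{thm:twopoint}, applied to $f_i$, gives
$$
\int_0^\infty\rho(1-\rho)\,\E_t(v_i)\,dt\le2(\lambda-1)\lambda c_i .
$$
By \eqref{eq:mixing} and $\int_0^\infty\rho(1-\rho)^2dt=\frac13$, the left-hand side is at least $\frac13\gamma\lambda c_i(1-c_i)$. Dividing by $\frac13\gamma\lambda c_i$ proves the claim.
\end{proof}

Next we bound a sum over all the eigenvalues, with no loss depending on their number.

\begin{claim}\label{claim:sum}
The number $W=\sum_ic_i(1-c_i)$ satisfies $W\le6\kappa$.
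\end{claim}

\begin{proof}[Proof of Claim \ref{claim:sum}]
Put
$$
h=h_t(x,y)=|\Pi_y^\perp(x-\rho y)|^2,\qquad\Psi(t)=\iint hK\ge0 .
$$
For fixed $y$ and $t$, the function $h$ is a polynomial in $x$, and
$$
L_xh=2\tr(\Pi_x\Pi_y^\perp)-2x\cdot\Pi_y^\perp(x-\rho y),\qquad\partial_th=2\rho\,y\cdot\Pi_y^\perp(x-\rho y).
$$
Both projections have rank $n$, so $2\tr(\Pi_x\Pi_y^\perp)=|\Pi_x-\Pi_y|^2=\sum_i|v_i(x)-v_i(y)|^2$. Therefore
$$
(\partial_t+L_x)h=\sum_i|v_i(x)-v_i(y)|^2-2h .
$$
By Lemma \ref{lem:heat}, \eqref{eq:parts} and \eqref{eq:mixing},
\begin{align*}
\Psi'(t)&=\iint\big((\partial_t+L_x)h+|p|^2h\big)K\\
&\ge2\sum_i\E_t(v_i)-2\Psi(t)\ \ge\ 2\gamma\lambda W(1-\rho)-2\Psi(t).
\end{align*}
We multiply by $e^{2t}$ and integrate. Since $\Psi\ge0$, we obtain
\begin{equation}\label{eq:psi}
\Psi(t)\ge2\gamma\lambda W\int_0^te^{-2(t-s)}(1-e^{-s})\,ds=\gamma\lambda W(1-\rho)^2 .
\end{equation}

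Up to a factor, $\Psi$ is the square term of the monotonicity formula, integrated over all centers. Indeed, $|q|^2=\rho^2\sigma^{-2}h$, so Proposition \ref{prop:monotonicity}(ii) and \eqref{eq:psi} give
$$
\frac{d}{dt}\int G_t\,d\mu=\iint|p|^2K=\iint|q|^2K=\frac{\rho^2}{\sigma^2}\Psi(t)\ge\gamma\lambda W\frac{\rho^2}{(1+\rho)^2}.
$$
By the same proposition, $\int G_t\,d\mu$ stays between $\lambda$ and $\lambda^2$. Hence
$$
\lambda(\lambda-1)\ge\gamma\lambda W\int_0^1\frac{\rho\,d\rho}{(1+\rho)^2}=\gamma\lambda W\Big(\log2-\frac12\Big).
$$
The claim follows, because $\log2-\frac12>\frac16$.
\end{proof}

Let $P$ be the span of those $e_i$ for which $c_i>0$. If $c_i=0$, then $\|f_i\|=0$; thus $V$ is supported in $P$. By \eqref{eq:kappa} and the two claims, every positive $c_i$ is greater than $\frac12$, and $W<\frac12$. Since $\sum_ic_i=n$, we get
$$
0\le\dim P-n=\sum_{c_i>0}(1-c_i)\le2W<1 .
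$$
Therefore $\dim P=n$, and $T_x=P$ for almost every $x$.

Finally, let $Y$ be a compactly supported $C^1$ vector field with values in $P$. Equation \eqref{eq:shrinker} for $X=e^{|x|^2/2}Y$ becomes $\int\dv_PY\,dV=0$. So the measure $V$ on $P$ has zero distributional gradient, which means that it is a constant multiple of $\HH^n|_P$. By the definition of the Gaussian area, the constant is $\lambda$.
\end{proof}

\subsection{Some examples}

\begin{example}\label{ex:spheres}
{\rm The sphere of radius $\sqrt n$ in $\R^{n+1}$ is a shrinker with Gaussian area $\big(\frac{n}{2\pi e}\big)^{n/2}\Vol(\Sp^n)$. These numbers tend to $\sqrt2$ (see \cite{Stone}). So $15/14$ cannot be replaced in Theorem \ref{thm:main} by a number greater than $\sqrt2$.}
\end{example}

\begin{example}
{\rm The condition $\vartheta\ge1$ in Definition \ref{def:varifold} is needed. Equation \eqref{eq:shrinker} is preserved when $V$ is multiplied by a positive constant, so without this condition a sphere could have any prescribed Gaussian area.}
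\end{example}

\subsection{Some direct consequences}
For a closed immersed $n$-dimensional submanifold $M$ of $\R^{n+k}$, put
$$
F_{x_0,\tau}(M)=(4\pi\tau)^{-n/2}\int_Me^{-|x-x_0|^2/(4\tau)} .
$$
The {\bf entropy} of $M$ is the supremum of $F_{x_0,\tau}(M)$ over all $x_0\in\R^{n+k}$ and $\tau>0$. The smooth mean curvature flow $M_t$ starting at $M$ exists on a maximal interval $[0,T)$, with $T<\infty$. It has at least one {\bf singular point}, that is, a point $x_0$ such that the second fundamental form is unbounded in every neighborhood of $(x_0,T)$.

We use three standard facts about a singular point $x_0$.
\begin{itemize}
\item[(a)] $F_{x_0,T-t}(M_t)$ is nonincreasing in $t$, and its limit, the {\bf Gaussian density} $\Theta(x_0,T)$, is at least $1$ (see \cite{Huisken} and \cite{White}).
\item[(b)] Along some sequence $t\to T$, the submanifolds $(2(T-t))^{-1/2}(M_t-x_0)$ converge as measures to an integral shrinker of Gaussian area $\Theta(x_0,T)$ (see \cite{Ilmanen}).
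\item[(c)] $\Theta(x_0,T)\ne1$ (see \cite{White}).
\end{itemize}

\begin{corollary}\label{cor:flow}
Let $M$ be a closed immersed submanifold of a Euclidean space, of any positive dimension and any codimension. Then the Gaussian density of its mean curvature flow is greater than $15/14$ at every singular point of the first singular time. In particular, the entropy of $M$ is greater than $15/14$.
\end{corollary}

\begin{proof}
If $\Theta(x_0,T)\le15/14$, then (b) and Theorem \ref{thm:main} give $\Theta(x_0,T)=1$, contrary to (c). By (a), the entropy of $M$ is at least $F_{x_0,T}(M)\ge\Theta(x_0,T)$.
\end{proof}

\section{A dimension-free Bernstein theorem}\label{sec:bernstein}

We now answer Question \ref{q:minimal}.

\begin{theorem}\label{thm:bernstein}
Let $V$ be a nonzero stationary integral $n$-varifold in $\R^{n+k}$. Then the following conditions are equivalent:
\begin{itemize}
\item[(1)] $V$ is an affine $n$-plane with multiplicity one;
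\item[(2)] $\theta^n(V)\le15/14$.
\end{itemize}
\end{theorem}

\begin{proof}
A plane has density $1$ at infinity, so (1) implies (2).

\medskip
\noindent$(2)\Longrightarrow(1)$. By Allard's compactness theorem for integral varifolds \cite{Allard}, there is a sequence $r_j\to+\infty$ such that $V_{0,r_j}$ converges to a stationary integral varifold $C$. It satisfies $\theta^n(C,0,r)=\theta^n(V)$ for all $r>0$. By Remark \ref{rem:cones}, $C$ is a shrinker with Gaussian area $\theta^n(V)$. Theorem \ref{thm:main} then gives $\theta^n(V)=1$.

Let $x_0$ be a point of the support of $V$. By monotonicity,
$$
1\le\theta^n(V,x_0,r)\le\theta^n(V)=1\qquad\text{for all }r>0 .
$$
So the translate of $V$ by $-x_0$ is a shrinker with $\lambda=1$, again by Remark \ref{rem:cones}. A second application of Theorem \ref{thm:main} gives (1).
\end{proof}

\subsection{Examples}

\begin{example}\label{ex:simons}
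{\rm For $j\ge4$, the cone $\{(x',x'')\in\R^j\times\R^j;\ |x'|=|x''|\}$ is area-minimizing, and its density tends to $\sqrt2$ as $j\to\infty$ (see \cite{IW}). It is the tangent cone at infinity of a smooth non-flat area-minimizing hypersurface (see \cite{HS}). Thus the constant in Theorem \ref{thm:bernstein} cannot exceed $\sqrt2$, even for smooth area-minimizing hypersurfaces. The cones and their links show the same for Corollaries \ref{cor:sphere} and \ref{cor:allard} below.}
\end{example}

\subsection{Consequences}

\begin{corollary}\label{cor:sphere}
Let $M$ be a closed $m$-dimensional manifold, $m\ge1$, minimally immersed in a unit sphere of any dimension. If $\Vol(M)\le\frac{15}{14}\Vol(\Sp^m)$, then the immersion is an embedding onto a great sphere.
\end{corollary}

\begin{proof}
The cone over $M$, counted with multiplicity, is a stationary integral $(m+1)$-varifold whose density at infinity is $\Vol(M)/\Vol(\Sp^m)$. By Theorem \ref{thm:bernstein}, it is a plane with multiplicity one. Hence the immersion is a one-sheeted covering of a great sphere.
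\end{proof}

\begin{corollary}\label{cor:allard}
Let $V$ be an integral $n$-varifold in an open subset of $\R^{n+k}$, whose first variation is given by a mean curvature vector in $L^s_{\rm loc}(V)$, with $n<s<\infty$. Let $x_0$ be a point of its support with $\theta^n(V,x_0)\le15/14$. Then $\theta^n(V,x_0)=1$, and near $x_0$ the support of $V$ is an embedded submanifold of class $C^{1,1-n/s}$.
\end{corollary}

\begin{proof}
Under these hypotheses, $V$ has a tangent cone at $x_0$ which is a stationary integral varifold with constant area ratio $\theta^n(V,x_0)\ge1$ (see \cite[\S\S17 and 42]{Simon}). By Theorem \ref{thm:bernstein}, this ratio is $1$. Allard's regularity theorem \cite{Allard} gives the stated regularity near any point of density $1$.
\end{proof}

We end with the setting of \cite{SS}. Let $X$ be an $n$-dimensional set definable in an o-minimal structure, and let $C(X,\infty)$ be its tangent cone at infinity. Assume that $X$ is Lipschitz normally embedded at infinity, that is, after removing a compact set, its inner and Euclidean distances are equivalent. The Kurdyka--Raby formula at infinity then gives
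\begin{equation}\label{eq:KR}
\theta^n(X)=\omega_n^{-1}\HH^n\big(C(X,\infty)\cap B_1(0)\big)
\end{equation}
(see \cite[Theorem 3.1 and Corollary 4.6]{SS}). In \cite[Theorem 4.1]{SS}, the cone $C(X,\infty)$ is assumed to be a linear subspace. For minimal submanifolds, a bound on its volume is enough.

\begin{corollary}
Let $X\subset\R^{n+k}$ be a properly embedded $n$-dimensional minimal submanifold which is definable in an o-minimal structure and Lipschitz normally embedded at infinity. If $\HH^n(C(X,\infty)\cap B_1(0))\le\frac{15}{14}\,\omega_n$, then $X$ is an affine $n$-plane.
\end{corollary}

\begin{proof}
By \eqref{eq:KR}, the stationary integral varifold $\HH^n|_X$ has density at infinity at most $15/14$, and Theorem \ref{thm:bernstein} applies.
\end{proof}

\end{document}
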